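# Constraint languages with few subpowers can be solved and compiled in NC

Claude

*Autonomous unpublished manuscript*

## Abstract

Knowledge compilation asks which systems of constraints can be turned into small representations that answer queries quickly. Berkholz, Mengel and Wilhelm classified the constraint languages for which DNNFs achieve this. If every format is admitted and variables may be projected away, polynomial size is possible exactly for the much larger class of languages with *few subpowers*. The known algorithms for this class are sequential.

We prove that the whole class lies in NC. For every language with few subpowers, one can find a solution, compile a formula to a size polynomial in its number of free variables, and compare two formulas, all in polylogarithmic parallel time. Thus compilation is either impossible in every format or efficiently parallelizable. We also show that every counting CSP is in NC or #P-complete.

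## 1 Introduction

Knowledge compilation studies representations of solution sets that are both small and easy to query [13]. Berkholz, Mengel and Wilhelm [5] determined the constraint languages whose instances have polynomial-size DNNFs. As they observe, the class is narrow. Over the Boolean domain it contains neither 2-SAT nor linear equations.

Both examples have good representations of another kind, namely a transitively closed implication graph and a basis. Their size is polynomial in the number of visible variables, however many auxiliary variables have been projected away. The languages for which any such format exists are those with *few subpowers* [6, 19]. They include all languages with a Mal'tsev or a near-unanimity polymorphism, and all languages that are tractable for counting.

The algorithms of Bulatov and Dalmau [9] and of Idziak et al. [19] for these languages process one constraint after another. It is natural to ask whether this is necessary. Some tractable languages, such as Horn clauses, give P-complete problems, and deciding which ones do is a main goal of the fine classification of CSPs [21].

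We show that it is never necessary for a compilable language: **every CSP with few subpowers is in NC**. The same holds for compiling formulas, for comparing them, and for subpower membership. Together with known lower bounds this gives three dichotomies:

- compilation is in NC or requires exponential size;
- entailment of formulas is in NC or coNP-hard;
- counting is in NC or #P-complete.

The algorithm removes the possible variable domains one at a time, treating all variables with a given domain simultaneously. If the domain has a non-abelian monolith, these variables are eliminated with the help of path consistency. If the monolith is abelian, linear algebra produces the obstructions to lifting a solution. We then convert these obstructions into an instance over smaller domains, using a gluing theorem for terms.

**Further related work.** Near-unanimity languages are in NL by a theorem of Barto, Kozik and Willard [4], which we use. Parallel algorithms for groups go back to McKenzie and Cook [23] and to Luks [22], whose layer-by-layer strategy is a model for ours. A recent preprint of Delic and Syed [14] announces a logspace-with-counting bound for the decision problem of Mal'tsev languages. That bound is sharper than ours in this special case, and we do not use it. We know of no earlier parallel algorithm for few subpowers in general.

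Subpower membership is studied in [10, 26]. Bulín and Kompatscher [11] conjectured that few subpowers give definitions of polynomial length, and noted the algorithmic value of computing them. We need such definitions as a tool, in a form computable in parallel, and construct them from scratch. The construction rests on the chain condition of Aichinger, Mayr and McKenzie [1, 2] (see also [25]) and on Pirashvili's vanishing lemma [24]. It is similar in spirit to the Krull filtrations of functor categories [27].

**Outline of the paper.** Section 2 collects the results we cite. Section 3 introduces the gluing property and states the main theorems, and Section 4 proves the gluing property. Section 5 contains the algorithms and Section 6 the matching lower bounds. Counting is treated in Section 7.

## 2 Preliminaries

**Constraints.** A constraint language $\Gamma$ is a finite set of relations over a finite domain $D$. It is fixed, and constants may depend on it. A *pp-formula* is a conjunction of $\Gamma$-atoms and equalities in which some variables are projected away. The relations defined by pp-formulas form the set $\langle\Gamma\rangle$. They are exactly the relations preserved by all polymorphisms of $\Gamma$ [17].

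In an *instance over* a finite set of finite algebras, each variable has one of these algebras as its domain. Each constraint has boundedly many distinct variables, and its relation is a subuniverse of the product of their domains. A relation is *full* on a coordinate if it projects onto the whole domain of that coordinate.

A *pattern* of an instance $I$ is an instance $P$ together with a map from its variables, called *vertices*, to the variables of $I$. The map must preserve domains and send constraints to constraints. The pattern has *width* at most $k$ if it has a path decomposition with bags of size at most $k$.

**Few subpowers.** $\Gamma$ has *few subpowers* if $\langle\Gamma\rangle$ contains at most $2^{n^{O(1)}}$ relations of arity $n$. By [6, 20] this holds if and only if, for some $e\ge3$, it has a polymorphism $p$ of arity $e+3$ satisfying
$$p(x,x,y,\;z,y,\dots,y)=y,\qquad p(y,x,x,\;y,\dots,z,\dots,y)=y. \tag{1}$$
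In the second identity, $z$ may stand in any one of the last $e-1$ positions. Note that $p$ is idempotent.

From now on all algebras lie in a variety with such a term $p$. This variety is congruence modular [6]. A *fork* of a relation at coordinate $i$ is the pair of $i$-th entries of two tuples that agree on all earlier coordinates.

**Fact A** ([6]; [2, Lemma 4.1]). Let $R'\subseteq R$ be subuniverses of a finite product of algebras. If they have the same forks and the same projections to fewer than $e$ coordinates, then $R'=R$.

**Congruences.** The *monolith* of a subdirectly irreducible algebra is its least nontrivial congruence. We use two consequences of commutator theory [16].

**Fact B.**

1. There is a term $m$ with $m(x,x,y)=y$ and the following properties for every abelian congruence $\theta$. Each $\theta$-class carries an abelian group, with any chosen element as zero, in which $m(x,y,z)=x-y+z$. Moreover, $\{(x,y,z,m(x,y,z)) : x\,\theta\,y\,\theta\,z\}$ is a subuniverse.
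2. Let $\eta$ be the kernel of a homomorphism onto a subdirectly irreducible algebra with non-abelian monolith. If $\alpha\cap\beta\subseteq\eta$ for congruences $\alpha,\beta$, then $\alpha\subseteq\eta$ or $\beta\subseteq\eta$.

The second item follows from $[\alpha\vee\eta,\beta\vee\eta]\subseteq[\alpha,\beta]\vee\eta$.

**Fact C** ([1, Section 5]). Let $Q$ be a finite set and $M$ a finite abelian group. Consider families of subgroups of $M^{Q^n}$, $n\ge1$, that are closed under permuting, identifying and adding variables. Every descending chain of such families stabilizes.

**Parallel algorithms.** An operation is *near-unanimity* if it returns $a$ whenever all arguments but at most one equal $a$.

**Fact D** ([4]). For a finite set $A$ and numbers $e,r$ there is $k_0$ with the following property. Let $I$ be an unsolvable instance with arity at most $r$ whose domains are subsets of $A$. Suppose each variable can be given an $e$-ary near-unanimity operation on its domain so that these operations jointly preserve all constraints. Then $I$ has an unsolvable pattern of width at most $k_0$.

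The theorem of [4] is stated for a single template. We apply it to the disjoint union of all pairs consisting of a subset of $A$ and a near-unanimity operation on it. The relations are all compatible relations of arity at most $r$ in which each coordinate stays within one summand. This template has a near-unanimity polymorphism.

Besides reachability and integer arithmetic, we use that the following are in NC:

- solving linear systems over fixed finite abelian groups [23];
- finding a maximal independent set in a hypergraph whose edges have bounded size [18].

## 3 Gluing of terms

A *class* $\mathcal K$ is a finite set of finite algebras that is closed, up to isomorphism, under subalgebras and quotients. Let $F(T)$ be the free algebra on a nonempty finite set $T$ in the variety generated by $\mathcal K$.

The elements of $F(T)$ are terms. Two terms are identified if they take the same value $t(u)$ at every point $u\colon T\to B$ with $\mathbf B\in\mathcal K$. A map $\alpha\colon T\to T'$ acts by renaming variables, and we write $\alpha t\in F(T')$ for the result. This makes $F$ a functor.

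A term in many variables is a large object. We want to describe it by polynomially many of its images in boundedly many variables.

**Definition 1.** A *frame* consists of a set $S=\{1,\dots,N\}$ and a family $\mathcal B$ of subsets of $S$ that contains all initial segments. A map $\kappa\colon S\to T$ is *$d$-local* if it is constant on the cells of a partition generated by at most $d$ members of $\mathcal B$. A partition of $S$ is $d$-local if its quotient map is.

A *$d$-local family* in a functor $F$ consists of elements $t_\kappa\in F(T)$, one for each $d$-local $\kappa\colon S\to T$, such that $\alpha t_\kappa=t_{\alpha\kappa}$ for all maps $\alpha$.

$F$ has the *gluing property* if for every $d$ there is $d'\ge d$ such that the following holds in every frame. For each $d'$-local family there is $t\in F(S)$ with $\kappa t=t_\kappa$ for all $d$-local $\kappa$.

For example, terms over the group $\mathbb Z_2$ are linear forms. A 3-local family assigns a sum of coefficients to each singleton and to each set $B\cap\{1,\dots,j\}$ with $B\in\mathcal B$. Induction on $j$ shows that the coefficients of the singletons add up correctly on every $B$.

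**Proposition 2.** For every class, $F$ has the gluing property.

**Corollary 3.** Fix a finite set of finite algebras in the variety generated by $\mathcal K$. Given tuples $a_1,\dots,a_N$ in a product $\mathbf B_1\times\dots\times\mathbf B_n$ of these algebras, one can compute in NC an instance whose solution set projects onto the subuniverse generated by the tuples. The instance is over a fixed finite set of finite algebras in the same variety.

*Proof.* Put $u_i(j)=a_j(i)$. The generated subuniverse is $\{(t(u_i))_i : t\in F(S)\}$. Let $\mathcal B$ consist of the initial segments and the sets $u_i^{-1}(b)$. Then every $u_i$ is $d$-local for $d=\max|B_i|$. Choose $d'$ by Proposition 2.

Introduce a variable $t_\pi$ with domain $F(S/\pi)$ for each of the $(n+N)^{O(1)}$ many $d'$-local partitions $\pi$. Whenever $\rho$ is coarser than $\pi$, require $t_\rho$ to be the image of $t_\pi$. The solutions are exactly the $d'$-local families. Finally, add variables $x_i$ and require $x_i$ to be the value of $t_{\ker u_i}$ at $u_i$. All constraints are graphs of homomorphisms, and the gluing property gives the claim. ∎

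We can now state the main theorems.

**Theorem 4.** Let $\Gamma$ be a constraint language.

1. If $\Gamma$ has few subpowers, then the following tasks are in NC.
   - (a) Decide whether a CSP($\Gamma$)-instance is solvable, and find a solution if it is.
   - (b) Given a pp-formula with $n$ free variables, compute an equivalent pp-formula of length $n^{O(1)}$, and $n^{O(1)}$ tuples that generate its relation.
   - (c) Decide whether one pp-formula entails another.
   - (d) Decide whether a given tuple lies in the least relation of $\langle\Gamma\rangle$ that contains a given list of tuples.
2. If $\Gamma$ does not have few subpowers, then every encoding of relations by bit strings needs $2^{\Omega(n)}$ bits for some $n$-ary relation in $\langle\Gamma\rangle$, and (c) is coNP-hard.

$\Gamma$ is *strongly balanced* [15] if the following holds for every pp-definable relation $R(\vec x,\vec y,\vec z)$. Form the matrix indexed by the values of $\vec x$ and $\vec y$ that counts the values of $\vec z$. Up to permuting rows and columns and deleting zero ones, it is block diagonal with positive blocks of rank one.

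**Theorem 5.** Let $\Gamma$ be a constraint language.

1. If $\Gamma$ is strongly balanced, then counting the solutions of a CSP($\Gamma$)-instance, or the tuples defined by a pp-formula, is in NC.
2. Otherwise, counting the solutions of CSP($\Gamma$)-instances is #P-complete.

The first items are our contribution. The second items are known.

## 4 Properties of Local Families

### 4.1 Non-abelian monoliths

The following lemma is a variant of the structure theorem of Kearnes and Szendrei [20]. We use it both here and in Section 5.

**Lemma 6.** Let $\mathbf A$ be subdirectly irreducible with non-abelian monolith $\mu$. Let $R$ be a subuniverse of a finite product of finite algebras. Let $W$ be a set of coordinates with domain $\mathbf A$ on which $R$ is full. Suppose a tuple $f$ satisfies:

1. on any set of fewer than $e$ coordinates, $f$ agrees with a tuple of $R$;
2. some tuple of $R$ agrees with $f$ outside $W$, and modulo $\mu$ on $W$.

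Then $f\in R$.

*Proof.* Suppose not. Restrict to a minimal set of coordinates on which $f$ agrees with no tuple of $R$. This set has at least $e$ elements. For each coordinate $x$ there is now a tuple $f^x\in R$ that differs from $f$ only at $x$. Replace each factor by the projection of $R$ onto it. Let $R'\supseteq R$ be maximal among the subuniverses of the product that omit $f$.

Fix a coordinate $u$ and write it last. We claim that
$$(g,a),\ (g,b),\ (g',a)\in R' \quad\Longrightarrow\quad (g',b)\in R'.$$
Otherwise, by maximality, some unary polynomial with constants from $R'$ maps $(g',b)$ to $f$. It acts coordinatewise and preserves $R'$. Applying it to all four tuples, we may assume $(g',b)=f$. For distinct coordinates $x_2,\dots,x_e\ne u$, the identities (1) give
$$f=p\big((g',a),(g,a),(g,b),f^u,f^{x_2},\dots,f^{x_e}\big)\in R',$$
a contradiction.

Hence the pairs $(a,b)$ with $(g,a),(g,b)\in R'$ for some $g$ form a congruence $\gamma_u$. Moreover, $R'$ is closed under replacing the $u$-th entry by a $\gamma_u$-equivalent one.

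Let $u\in W$ and suppose $\gamma_u$ is trivial. Then in $R'$ the entry at $u$ is determined by the other entries. By Fact B.2 it is determined by a single entry $y$. Comparing $f^u$ with a tuple that agrees with $f$ on $\{u,y\}$ yields $f^u=f$, which is impossible. So $\gamma_u\supseteq\mu$ for all $u\in W$, and assumption 2 gives $f\in R'$, a contradiction. ∎

### 4.2 Modules

A *module* is a functor $L$ from nonempty finite sets to abelian groups. It is *tame* if all $L(T)$ are finite and there is a *bound* $q$ such that $f\in L(T)$ vanishes whenever $\kappa f=0$ for all $\kappa\colon T\to[q]$. Every larger number is then a bound too.

**Lemma 7.** A tame module satisfies the descending chain condition on submodules. Its submodules and quotients are tame.

*Proof.* The map $f\mapsto(\kappa\mapsto\kappa f)$ embeds $L(T)$ into the functions $[q]^T\to L([q])$. So Fact C gives the chain condition, which passes to quotients. Submodules are clearly tame.

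In a quotient, let $Z_j$ be the submodule of elements killed by all maps to $[j]$. These submodules decrease with $j$, and $Z_j(T)=0$ for $j\ge|T|$. Hence some $Z_j$ is zero. ∎

Given a frame, let $h(T)=\mathbb Z[T^S]$. Let $h_d$ be the submodule spanned by the $d$-local maps, and put $X_d=h/h_d$.

Call $L$ *good* if for all $i\ge1$ and all $d$ there is $d'\ge d$ such that, in every frame, the quotient map $X_d\to X_{d'}$ induces the zero map
$$\operatorname{Ext}^i(X_{d'},L)\to\operatorname{Ext}^i(X_d,L).$$

The module $h$ is projective, with $\operatorname{Hom}(h,L)=L(S)$, and $\operatorname{Hom}(h_d,L)$ is the group of $d$-local families. So $\operatorname{Ext}^1(X_d,L)$ is the group of $d$-local families modulo those induced by elements of $L(S)$. In particular, **good modules have the gluing property**.

Let $0\to L'\to L\to L''\to0$ be exact. Consider the exact sequence
$$\operatorname{Ext}^i(X_d,L')\to\operatorname{Ext}^i(X_d,L)\to\operatorname{Ext}^i(X_d,L'')\to\operatorname{Ext}^{i+1}(X_d,L').$$
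Increasing $d$ twice, we obtain:

$(\ast)$ If $L'$ is good, then $L$ is good if and only if $L''$ is good.

Our goal is to show that every tame module is good.

### 4.3 Difference operators and rank

By linearity, each $a\in\mathbb Z[T^S]=\mathbb Z[T]^{\otimes S}$ defines a map $L(S)\to L(T)$. By an *ideal* we mean a graded ideal of the tensor algebra of $\mathbb Z[T]$ that is invariant under permuting tensor factors. The product $\mathfrak a\mathfrak b$ is the least such ideal containing all $a\otimes b$. This product is commutative and distributes over sums.

We use the following notation.

- $\Pi_r(T)$ is the set of partitions of $T$ into exactly $r$ blocks.
- For a partition $\pi$, the ideal $\mathfrak p_\pi$ is generated by the differences $t-t'$ of elements in a common block.
- For $t\in T^r$, put $v_t=\bigotimes_{i<j}(t_i-t_j)$. The ideal $\mathfrak v(r,n)$ is generated by all $v_t^{\otimes n}$.

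Let $V_{r,n}L(T)$ be spanned by the images of the operators in $\mathfrak v(r,n)$. This defines a submodule of $L$ that decreases with $n$.

Let $Y_n$ index the tensor factors of $v_t^{\otimes n}$. Then $V_{r,n}L(T)$ is the sum, over $t\in T^r$, of the images of
$$\mathrm{id}\otimes v_t^{\otimes n}\colon L(T\sqcup Y_n)\to L(T).$$

We say that $L$ has *rank below $r$* if $V_{r,n}L=0$ for some $n$. Only the zero module has rank below 1. A tame module with bound $q$ has rank below $q+1$, since every map to $[q]$ kills $v_t$ for $t\in T^{q+1}$.

**Lemma 8.** Let $T$ be finite, and let $\pi,\rho$ range over $\Pi_r(T)$.

1. For all $t\in T^r$, all $k$, and all sufficiently large $n$, we can write $v_t^{\otimes n}=\sum_\pi w_\pi$ with $w_\pi\in\prod_{\rho\ne\pi}\mathfrak p_\rho^k$.
2. If $|T|\ge r$, then for every $n$ there is $k$ with $\prod_\pi\mathfrak p_\pi^k\subseteq\mathfrak v(r+1,n)$.

*Proof.* (1) If $|T|<r$, then $v_t=0$. Otherwise let $\pi\ne\rho$. Their finest common coarsening has fewer than $r$ blocks, so $v_t\in\mathfrak p_\pi+\mathfrak p_\rho$. Thus $v_t^{\otimes 2k}\in\mathfrak p_\pi^k+\mathfrak p_\rho^k$. Multiply these relations over all unordered pairs $\{\pi,\rho\}$. In each term of the expansion, at most one partition is never chosen.

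(2) Put $\mathfrak a=\prod_\pi\mathfrak p_\pi$, and suppose that $\mathfrak v(r+1,n)$ contains no power of $\mathfrak a$. These powers are finitely generated. So there is an ideal $\mathfrak q\supseteq\mathfrak v(r+1,n)$ that is maximal among those containing no power of $\mathfrak a$.

As in a commutative ring, $\mathfrak q$ is prime: if $\mathfrak q+\mathfrak b$ and $\mathfrak q+\mathfrak c$ contain powers of $\mathfrak a$, then so does $\mathfrak q+\mathfrak b\mathfrak c$. Hence any $r+1$ elements of $T$ include two whose difference lies in $\mathfrak q$. The equivalence relation $t-t'\in\mathfrak q$ therefore has at most $r$ classes, and some $\pi\in\Pi_r(T)$ refines it. Then $\mathfrak a\subseteq\mathfrak p_\pi\subseteq\mathfrak q$, a contradiction. ∎

### 4.4 Graded modules

A module $G$ is *$r$-graded* if $G(T)=\bigoplus_{\pi\in\Pi_r(T)}G_\pi(T)$ and, for every $\alpha\colon T\to T'$, the $\rho$-component of $\alpha G_\pi(T)$ vanishes unless $\pi=\alpha^{-1}\rho$. It has *degree below $k$* if, for all $T$ and $\pi$, the image of every operator in $\mathfrak p_\pi^k$ has zero $\pi$-component.

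**Lemma 9.** An $r$-graded module $G$ of degree below $k$, where $k\ge1$, is good.

*Proof.* We show that $d'=2d+2k$ works.

*Splitting by partitions.* Let $\mathcal P$ be the category of pairs $(T,\rho)$, where $\rho$ is any partition of $T$. Its morphisms are the maps $\alpha\colon(T,\alpha^{-1}\rho')\to(T',\rho')$. The components of $G$, extended by zero, form a functor $H$ on $\mathcal P$.

Forming $\bigoplus_\rho H(T,\rho)$ is right adjoint to regarding a module as a functor on $\mathcal P$. Both constructions are exact. Hence $\operatorname{Ext}^i(X_d,G)=\operatorname{Ext}^i_{\mathcal P}(X_d,H)$.

On $\mathcal P$ we have $X_d=\bigoplus_\pi X_{d,\pi}$, where $\pi$ ranges over the partitions of $S$, and $X_{d,\pi}(T,\rho)$ is spanned by the maps $\kappa$ with $\kappa^{-1}\rho=\pi$. If $\pi$ is not $d$-local, then no such $\kappa$ is $d$-local. In that case $X_{d,\pi}$ is representable and has no higher Ext. So fix a $d$-local $\pi$.

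*Adding base points.* Choose $s_B\in B$ for each block $B$ of $\pi$. Let $\mathcal C$ be the category of objects of $\mathcal P$ equipped with points $t_B$, $B\in\pi$, that lie in distinct blocks. Restriction from $\mathcal P$ to $\mathcal C$ has an exact left adjoint, which sums over all choices of these points.

Let $g$ be the functor on $\mathcal C$ represented by $(S,\pi,(s_B))$, and let $g_d$ be its $d$-local part. The left adjoint sends $g/g_d$ to $X_{d,\pi}$. It therefore suffices to show that $g/g_d\to g/g_{d'}$ induces zero on $\operatorname{Ext}^i_{\mathcal C}(-,H)$.

*Telescoping.* For $j\in B$ write $b_j=t_B$. Let $S_0$ be $S$ without the points $s_B$. Expand a basis element $\kappa=\bigotimes_j\kappa(j)$ of $g$ by writing
$$\kappa(j)=b_j+(\kappa(j)-b_j)\qquad(j\in S_0).$$
Group the terms having at least $k$ differences according to their $k$ largest difference positions. This gives $\mathrm{id}=\sum_J\tau_J$, where $J$ ranges over the subsets of $S_0$ with $|J|\le k$. The $j$-th factor of $\tau_J(\kappa)$ is

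- $\kappa(j)-b_j$ if $j\in J$;
- $\kappa(j)$ if $|J|=k$ and $j<\min J$;
- $b_j$ otherwise.

Each $\tau_J$ is a natural endomorphism of $g$. Two initial segments isolate any single element of $S$. So $\tau_J(g)\subseteq g_{d'}$ if $|J|<k$, and $\tau_J(g_d)\subseteq g_{d'}$ if $|J|=k$.

Let $|J|=k$. Let $g'$ be represented by the restriction of $(S,\pi,(s_B))$ to the base points and the elements below $\min J$. Let $g'_d$ be spanned by the restrictions of the $d$-local maps. Let $W_j$ be spanned by the differences $t-b_j$ with $t$ in the block of $b_j$, and put $W=\bigotimes_{j\in J}W_j$. By its formula, $\tau_J$ induces a composite
$$g/g_d\longrightarrow (g'/g'_d)\otimes W\longrightarrow g/g_{d'}.$$

*Vanishing.* It remains to show that $\operatorname{Ext}^i_{\mathcal C}(Z\otimes W,H)=0$ for every functor $Z$. This is Pirashvili's argument.

The values of $W$ are free groups, so tensoring a resolution of $Z$ by sums of representables with $W$ preserves exactness. Suppose $Z$ is represented by an object on a set $T$. Form the object $T\sqcup J$ in which each $j$ joins the block of $b_j$. Then $Z\otimes W$ is the direct summand of the functor represented by $T\sqcup J$ that is cut out by the idempotent
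$$\varepsilon=\mathrm{id}_T\otimes\bigotimes_{j\in J}(j-b_j).$$
So $Z\otimes W$ is projective, and $\operatorname{Hom}(Z\otimes W,H)=\varepsilon H(T\sqcup J)$. This group is zero because $G$ has degree below $k$. ∎

**Lemma 10.** Let $L$ be tame of rank below $r+1$, and put $L_0=\bigcap_nV_{r,n}L$. Then $L_0$ is a quotient of a tame $r$-graded module of bounded degree by a submodule of rank below $r$.

*Proof.* Let $q\ge r$ be a bound for $L$. By Lemma 8.2, choose $k\ge1$ such that all operators in $\prod_{\pi\in\Pi_r([q])}\mathfrak p_\pi^k$ act as zero on $L$.

*A supply of graded modules.* For a finite set $U$, define a module $E$ by
$$E(T)=\bigoplus_{t\in T^r}E_t,\qquad E_t=\varinjlim_n\mathbb Z[T]^{\otimes(U\sqcup Y_n)},$$
with transition maps $x\mapsto x\otimes v_t$. For an ideal $\mathfrak a$, let $\mathfrak aE_t$ consist of the elements that have a representative in $\mathfrak a$. Put
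$$\bar E_\pi(T)=\bigoplus_tE_t/\mathfrak p_\pi^kE_t,\qquad \bar E(T)=\bigoplus_{\pi\in\Pi_r(T)}\bar E_\pi(T).$$

A map $\alpha$ sends $\mathfrak p_{\alpha^{-1}\rho}$ into $\mathfrak p_\rho$. If $\alpha^{-1}\rho$ has fewer than $r$ blocks, then $v_{\alpha t}\in\mathfrak p_\rho$, so $E_{\alpha t}$ has zero image in $\bar E_\rho$. Thus $\bar E$ is an $r$-graded module, and the diagonal map $E\to\bar E$ is natural.

For $x\in E_t$, Lemma 8.1 gives $x=\sum_\pi x\otimes w_\pi$. The summand $x\otimes w_\pi$ has the same image as $x$ in $\bar E_\pi$, and zero image in the other components. So $E\to\bar E$ is onto. The same formula shows that its kernel lies in $\bigoplus_t(\prod_\pi\mathfrak p_\pi^k)E_t$.

We check that $\bar E$ has degree below $k+r$. The group $E(S')$ is spanned by the maps $\xi\colon[r]\sqcup U\sqcup Y_n\to S'$. Apply to $\xi$ a pure tensor with $k+r$ factors that are differences within blocks of $\pi$. At least $k$ of these factors sit at positions $s\notin\xi([r])$. Such a factor $t-t'$ contributes
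$$t^{\otimes\xi^{-1}(s)}-t'^{\otimes\xi^{-1}(s)},$$
which is zero or lies in $\mathfrak p_\pi$. So the result lies in $\bigoplus_t\mathfrak p_\pi^kE_t$.

*Covering $L_0$.* Since $L(U)$ is finite, $L_0(U)$ is spanned by elements $f$ that, for some $t\in U^r$, lie in the image of $\mathrm{id}\otimes v_t^{\otimes n}$ for every $n$. For such an $f$, consider the sets
$$\{f_n\in L([r]\sqcup U\sqcup Y_n) : (t\otimes\mathrm{id}_U\otimes v_t^{\otimes n})f_n=f\}.$$
They are finite and nonempty, and $\mathrm{id}\otimes v_{(1,\dots,r)}$ maps each into the preceding one. König's lemma gives a compatible sequence $(f_n)$.

The rule $x\mapsto(t'\otimes x)f_n$ for $x\in E_{t'}$ now defines a morphism $E\to L_0$ whose image contains $f$. It kills the kernel of $E\to\bar E$. For $T=[q]$ this follows from the choice of $k$, and for other $T$ from tameness.

Taking the direct sum over all $U=[1],[2],\dots$ and all such $f$, we obtain a surjection $\varphi\colon\hat G\to L_0$, where $\hat G$ is $r$-graded of degree below $k+r$.

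*Making the cover tame.* Let $K(T)$ consist of the $z\in\hat G(T)$ such that
$$\varphi((\kappa z)_\rho)=0\quad\text{for all }\kappa\colon T\to[q]\text{ and }\rho\in\Pi_r([q]).$$
This is a graded submodule, and it lies in $\ker\varphi$ because $L$ is tame. By construction, $G=\hat G/K$ has finite values and bound $q$. Let $M$ be the kernel of $G\to L_0$.

Apply Lemma 8.1 to $[q]$ with exponent $k+r$, choosing one $n$ for all $t$. Let $z=(\mathrm{id}\otimes v_t^{\otimes n})y$ with $y\in M([q]\sqcup Y_n)$. Then $z=\sum_\rho(\mathrm{id}\otimes w_\rho)y$. Each summand lies in $M$, and by the degree bound it lies in $G_\rho([q])$.

Hence all components of all elements of $V_{r,n}M([q])$ lie in $M$. By the definition of $K$, this gives $V_{r,n}M=0$. ∎

**Proposition 11.** Every tame module is good.

*Proof.* We use induction on the rank. Let $L$ be tame of rank below $r+1$. By Lemma 7, $L_0=V_{r,n}L$ for some $n$. So $L/L_0$ is tame of rank below $r$, and it is good by induction.

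Write $L_0=G/M$ as in Lemma 10. The module $G$ is good by Lemma 9, and $M$ is good by induction. By $(\ast)$, first $L_0$ and then $L$ is good. ∎

### 4.5 Proof of Proposition 2

We use induction on the number of isomorphism types in $\mathcal K$. The claim is trivial if all members have one element. Otherwise, remove a member $\mathbf A$ of maximum size. This leaves a class $\mathcal K'$, with free algebras $F'=F/\theta$.

If $\mathbf A$ is not subdirectly irreducible, then $F'=F$ and we are done. So let $\mu$ be its monolith.

Given $d$, we choose $d_1\ge d$ below, and take $d'$ from the gluing property of $F'$ for $d_1$. Then for every $d'$-local family $(t_\kappa)$ in $F$ there is $g\in F(S)$ with
$$\kappa g\;\theta\;t_\kappa\qquad\text{for all $d_1$-local }\kappa.$$

*Non-abelian $\mu$.* Take $d_1=ed$. Consider all $d$-local points $u\colon S\to B$ whose image generates an algebra $\mathbf B\in\mathcal K$. Let $f(u)$ be the value of $t_u\in F(B)$ in $\mathbf B$. Let $R=\{(t(u))_u : t\in F(S)\}$, and let $W$ be the set of points with $\mathbf B=\mathbf A$.

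Fewer than $e$ points factor through a common $d_1$-local surjection $\kappa$. Lifting $t_\kappa$ along a section of $\kappa$ verifies assumption 1 of Lemma 6. The term $g$ verifies assumption 2.

So some $t$ satisfies $t(u)=f(u)$ at all these points. Terms are determined by their values, so $\kappa t=t_\kappa$ for every $d$-local $\kappa$.

*Abelian $\mu$.* A homomorphism from $F(T)$ to a member of $\mathcal K$ either collapses $\theta$, or is onto $\mathbf A$ and maps $\theta$ into $\mu$. Hence $\theta$ is abelian.

Let $L(T)$ be the $\theta$-class of a new variable $x_0$ in $F(T\sqcup\{x_0\})$, with $x_0$ as zero. By Fact B.1 this is a module. It is tame with bound $|A|$, because terms are determined by their values. Take $d_1$ from its gluing property.

The elements $m(t_\kappa,\kappa g,x_0)$ form a $d_1$-local family in $L$, since $m(\kappa g,\kappa g,x_0)=x_0$. Let $s\in L(S)$ glue this family, and let $t$ arise from $s$ by substituting $g$ for $x_0$. For every $d$-local $\kappa$ we get
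$$\kappa t=m(t_\kappa,\kappa g,\kappa g)=t_\kappa. \qquad ∎$$

## 5 Algorithms

In Sections 5.1 and 5.2, the only basic operation is $p$. So all algebras are idempotent, and all congruence classes are subuniverses.

**Proposition 12.** For every class $\mathcal K$ and every arity bound $r$, there is an NC algorithm that finds a solution of an instance over $\mathcal K$ or reports that none exists.

Whenever this statement holds for a class, it has two consequences.

- **Other domains.** It extends to any fixed finite set of finite algebras in the variety generated by the class. Each such algebra is a quotient of a subalgebra of a finite product of members of the class. So we can replace variables by tuples and constraints by their preimages.
- **Generators.** We can compute in NC a generating set of size $O(n^e)$ for the projection of a solution set onto $n$ given variables. By Fact A it suffices to find witnesses for all forks and all small projections. These are independent search problems, each on one or two copies of the instance.

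We prove the proposition by induction on the class. Choose $\mathbf A$ and $\mathcal K'$ as in Section 4.5, and call the algorithm for $\mathcal K'$ the *oracle*. If $\mathbf A$ is not subdirectly irreducible, the first consequence applies. So let $\mu$ be its monolith.

In both cases below we make a constant number of rounds of parallel oracle calls, each of polynomial size. Since the induction has constant depth, this gives an NC algorithm.

Let $I$ be the input. We may assume that every variable occurs in a constraint. Variables with domain $\mathbf A$ are called *$\mathbf A$-variables*.

### 5.1 Elimination of variables with a non-abelian monolith

A *marking* $\sigma$ assigns to some variables a subset of their domain. This subset is a singleton or, for an $\mathbf A$-variable, possibly a $\mu$-class. The marking is *complete* if it marks all variables. A solution of a pattern *respects* $\sigma$ if every vertex over a marked variable $x$ takes a value in $\sigma(x)$.

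Put $c=\max(r,e|A|)$, and put $k=k_0+r$ with $k_0$ from Fact D.

**Lemma 13.** Let $P$ be an instance of arity at most $r$ whose solution set is full on a set $U$ of $\mathbf A$-variables. Suppose that every other variable occurs in at most one constraint. Let $\sigma$ be a complete marking. If the marks of any $c$ or fewer variables are respected by some solution, then all marks are respected by one solution.

*Proof.* Replace each variable outside $U$ that is marked by a $\mu$-class by its quotient, and replace its constraint by the image. For each $x\in U$, add a variable $\bar x$ with the constraint $\bar x=x/\mu$.

Call a relation *decomposable* if it is the conjunction of its projections to at most $c$ coordinates. The solution set $R$ is decomposable. We show that projecting away some $x\in U$, while keeping $\bar x$, preserves this property.

Let $g$ be an assignment to the other coordinates whose restrictions to at most $c$ coordinates all extend to tuples of $R$. For each set $Y$ of at most $e-2$ of these coordinates, let $A_Y$ be the set of values of $x$ that are compatible with $g|_Y$ in $R$.

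Any $|A|$ of the sets $A_Y$ intersect, because together they involve at most $c$ coordinates. Hence all of them share an element $a$. Taking $Y=\{\bar x\}$ shows $a\in g(\bar x)$.

Let $X$ be a set of at most $c$ coordinates that contains $x$. Apply Lemma 6, with $W=\{x\}$, to the projection of $R$ onto $X$ and to the tuple $(a,g)|_X$. Assumption 1 holds by the choice of $a$ and $g$. Assumption 2 holds because $g$ extends from $(X\setminus\{x\})\cup\{\bar x\}$. Since $R$ is decomposable, $(a,g)\in R$, as required.

Now project away, one after another, all $x\in U$ that are marked by $\mu$-classes. Then $\sigma$ describes a single tuple, and decomposability proves the lemma. ∎

Let $W$ be a set of $\mathbf A$-variables of $I$. A *$W$-pattern* is a pattern of $I$ in which each vertex over a variable outside $W$ occurs in at most one constraint. Let $I_W$ be the $W$-pattern obtained from $I$ by giving each constraint its own copies of the variables outside $W$.

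**Lemma 14.** Suppose that the solution set of $I_W$ is full on $W$. If no solution of $I_W$ respects a complete marking $\sigma$, then the same is true of some $W$-pattern of width at most $k$.

*Proof.* If a single constraint has no tuple respecting $\sigma$, it is the required pattern. So assume otherwise.

We take as coordinates the following pairs $(v,\vec a)$, where $v$ is a vertex of $I_W$ and $\vec a$ is an $e$-tuple over its domain.

- For $v\in W$, the tuple $\vec a$ lies within one $\mu$-class and is constant except in at most one place.
- For $v\notin W$, the tuple $\vec a$ is constant.

Let $f(v,\vec a)$ be the majority entry of $\vec a$. Let $R$ be generated by the $e$ tuples $(a_i)_{(v,\vec a)}$ and by the tuples $(s(v))_{(v,\vec a)}$, where $s$ ranges over the solutions of $I_W$.

Then $R$ is full on the coordinates over $W$. On fewer than $e$ coordinates, $f$ agrees with one of the first $e$ generators. The first generator agrees with $f$ modulo $\mu$ over $W$, and exactly elsewhere. So $f\in R$ by Lemma 6.

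Thus there are a term $t$ and solutions $s_1,\dots,s_j$ such that the operations
$$n_v(\vec a)=t(\vec a,s_1(v),\dots,s_j(v))$$
are idempotent, and are near-unanimity on each $\mu$-class when $v\in W$. They jointly preserve the constraints. As idempotent polynomials, they also preserve all marks.

Now restrict every vertex to its mark, and project each constraint onto its variables in $W$. The resulting instance on $W$ is unsolvable and satisfies the hypothesis of Fact D. It therefore has an unsolvable pattern of width at most $k_0$. Restoring the private vertices of each constraint increases the width by at most $r$. ∎

Call a marking *consistent* if every pattern of $I$ of width at most $k+1$ has a solution that respects it. Inconsistency can be tested in NL, as in [12]. One generates the pattern bag by bag and stores the set of extendable assignments to the current bag.

A complete marking is *locally consistent* if its restriction to every set of at most $c$ variables is consistent. Every complete marking respected by a solution of $I$ is locally consistent.

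Suppose we fix, for each variable, whether its mark is a singleton or a $\mu$-class. Then the consistent markings of a given set of variables form a subuniverse, because we can apply $p$ to solutions of patterns. So local consistency is expressed by an instance of arity $c$, computable in NC.

For an $\mathbf A$-variable $z$, let $E_z$ be the set of all $b\in A$ for which some locally consistent marking has $\sigma(z)=\{b\}$ and marks all other $\mathbf A$-variables by $\mu$-classes. This set is a subuniverse. It contains the value of $z$ in every solution of $I$, and we compute it with $|A|$ oracle calls.

Call $z$ *wide* if $E_z=A$. The key point is that this computation never has to be iterated.

**Lemma 15.** Let $W$ be any set of wide variables. Then every locally consistent complete marking $\sigma$ is respected by a solution of $I_W$.

*Proof.* We use induction on $|W|$. For $W=\emptyset$ the constraints are independent, and the claim holds because $c,k\ge r$.

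Assume the claim for $W$. By the definition of wide variables, the solution set of $I_W$ is then full on $W$. Let $x\notin W$ be wide, and suppose that no solution of $I_{W\cup\{x\}}$ respects $\sigma$.

For $a\in\sigma(x)$, let $\sigma_a$ arise from $\sigma$ by changing the mark of $x$ to $\{a\}$. No solution of $I_W$ respects $\sigma_a$. By Lemma 14, the same holds for some $W$-pattern $P_a$ of width at most $k$.

Take the disjoint union of the $P_a$ and identify all vertices over $x$. This gives a $(W\cup\{x\})$-pattern $P$ of width at most $k+1$, and no solution of $P$ respects $\sigma$.

For every wide $z$ and every $b\in A$, the marking $z\mapsto\{b\}$ is consistent. So the solution set of $P$ is full on all vertices over $W\cup\{x\}$. By Lemma 13, there are at most $c$ vertices whose marks cannot be respected together. This contradicts the local consistency of $\sigma$. ∎

**The algorithm.** Compute the sets $E_z$, and reject if one of them is empty. Then search for a locally consistent complete marking $\sigma$ that uses $\mu$-classes for the wide variables and singletons for all others. For a non-wide $\mathbf A$-variable $z$, the singleton is taken from $E_z$. This is an instance over $\mathcal K'$, so the oracle solves it.

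If there is no such marking, then $I$ is unsolvable. If there is one, apply Lemma 15 to the set of all wide variables. All copies of any other variable receive the same value, so $I$ has a solution respecting $\sigma$.

To find this solution, form a hypergraph on the pairs $(x,a)$ with $x$ wide and $a\in\sigma(x)$. Its edges are

- the sets $\{(x,a),(x,a')\}$ with $a\ne a'$, and
- the sets of at most $c$ pairs on distinct variables for which the corresponding refinement of $\sigma$ is not locally consistent.

An independent set describes a locally consistent refinement of $\sigma$. By Lemma 15 it extends to a solution, and the pairs of that solution again form an independent set. So a maximal independent set assigns a value to every wide variable, and together with $\sigma$ it is a solution. We find one in NC by [18].

### 5.2 Elimination of variables with an abelian monolith

Let $\bar I$ be the instance obtained by factoring every $\mathbf A$-variable by $\mu$ and replacing each constraint by its image. We reject if $\bar I$ is unsolvable.

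For an $\mathbf A$-variable $z$, let $E_z$ now be the union of the classes that $z$ takes in solutions of $\bar I$. The oracle computes these subuniverses. As before, $z$ is *wide* if $E_z=A$.

Let $\mathbf B$ be the algebra of all families $b=(b_C)_C$, where $b_C$ is a tuple of the constraint $C$, such that entries for the same variable agree. For $\mathbf A$-variables we only require agreement modulo $\mu$. Every solution of $\bar I$ comes from such a family.

Let $\nu$ be the congruence of $\mathbf B$ that relates two families if they agree modulo $\mu$ at wide variables and exactly elsewhere. By Fact B.1, each $\nu$-class is a product of explicitly given cosets in products of $\mu$-classes. Linear conditions on a given $\nu$-class can therefore be solved in NC.

View $\mu$ as a subalgebra of $\mathbf A^2$. Identify two pairs from the same $\mu$-class if they have the same difference. By Fact B.1 this is a congruence, and we call the quotient $\mathbf M$. The images of the pairs $(a,a)$ form a subuniverse of $\mathbf M$, whose elements we call *zeros*.

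A *link* is a triple $\ell=(x,C,C')$, where $x$ is a wide variable occurring in the constraints $C$ and $C'$. It defines a homomorphism
$$\delta_\ell\colon\mathbf B\to\mathbf M,\qquad \delta_\ell(b)=b_C(x)-b_{C'}(x).$$
Order the links linearly, and put $\nu_\ell=\nu\cap\bigcap_{\ell'<\ell}\ker\delta_{\ell'}$.

**Lemma 16.** For each link $\ell=(x,C,C')$, one of the following holds.

1. $\delta_\ell$ is constant on every $\nu_\ell$-class.
2. On the $\nu_\ell$-class of any $b$, the map $\delta_\ell$ takes every difference available in the $\mu$-class of $b_C(x)$.

*Proof.* Let
$$\gamma=\{(a,\ a+\delta_\ell(b')-\delta_\ell(b)) : b\;\nu_\ell\;b',\ \ a\;\mu\;b_C(x)\}.$$
The second entry is obtained by applying $m$ to $\mu$-related elements. So $\gamma$ is a subuniverse of $\mathbf A^2$ by Fact B.1. It is contained in $\mu$, and it is reflexive because $x$ is wide. Since $m$ is a Mal'tsev operation on $\mu$-classes, $\gamma$ is a congruence. Hence $\gamma$ is trivial or equals $\mu$.

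If $\gamma$ is trivial, case 1 holds. Otherwise let $b''\in B$. Every difference in the $\mu$-class of $b''_C(x)$ has the form $\delta_\ell(b')-\delta_\ell(b)$, where $b\;\nu_\ell\;b'$ and $b_C(x)$ lies in that class. The family $m(b',b,b'')$ is $\nu_\ell$-related to $m(b,b,b'')=b''$. Its $\delta_\ell$-value is $\delta_\ell(b')-\delta_\ell(b)+\delta_\ell(b'')$. This gives case 2. ∎

Call $\ell$ a *pivot* in case 2. All links can be classified in parallel. For each link, use the oracle to find $b\in B$ with $b_C(x)$ in a nontrivial $\mu$-class. Then test by linear algebra whether $\delta_\ell$ is constant on the $\nu_\ell$-class of $b$.

Induction along the order of the links shows two things.

- Every $\nu$-class contains a family whose differences at all pivots are zeros.
- Any two such families in one class have the same differences at all links.

Let $I'$ be obtained from $I$ by factoring the wide variables by $\mu$ and restricting every other $\mathbf A$-variable $z$ to $E_z$. This is an instance over $\mathcal K'$, and every solution of $I$ induces a solution of $I'$.

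A solution $s$ of $I'$ determines a $\nu$-class. Choose $b$ in this class with zeros at all pivots, and put $\varphi_\ell(s)=\delta_\ell(b)$. This is well defined and computable in NC. The pairs $(s,b)$ that arise form a subuniverse, so $\varphi_\ell$ is a homomorphism. By construction,
$$s\text{ lifts to a solution of }I\iff\text{every }\varphi_\ell(s)\text{ is a zero}. \tag{2}$$

**The algorithm.** Use the oracle to compute generators $a_1,\dots,a_N$ of the solution set of $I'$, rejecting if there is no solution. Compute all values $\varphi_\ell(a_j)$.

The image of $\varphi_\ell$ is the subalgebra of $\mathbf M$ generated by these values. It is a homomorphic image of the solution set of $I'$, so it lies in the variety generated by $\mathcal K'$. There are only finitely many subalgebras of $\mathbf M$.

We may therefore apply Corollary 3, for $\mathcal K'$, to the tuples $(a_j,(\varphi_\ell(a_j))_\ell)$. It gives an instance that defines the relation
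$$\{(s,(\varphi_\ell(s))_\ell) : s\text{ solves }I'\}.$$
Add the unary constraints that all $\varphi_\ell$-coordinates are zeros, and call the oracle.

By (2), the oracle finds a solution if and only if $I$ is solvable. In that case, one more linear system lifts $s$ to a solution of $I$. This completes the proof of Proposition 12. ∎

### 5.3 Parallel compilation

*Proof of Theorem 4.1.* Item (a) is Proposition 12 for the class of all quotients of subalgebras of $(D;p)$.

For (b), an unsatisfiable input is replaced by a fixed unsatisfiable formula. Otherwise, compute $O(n^e)$ generators as described after Proposition 12. Apply Corollary 3 to them, now for the algebra of all polymorphisms of $\Gamma$.

Each $F(T)$ is then a subuniverse of $D^{D^T}$. So every variable of the resulting instance is a bounded tuple of variables over $D$. Every constraint is one of finitely many invariant relations, and we replace it by a fixed pp-definition.

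For (c), test in parallel whether each generator of the first relation satisfies the second formula.

For (d), apply Corollary 3, fix the variables $x_i$ to the entries of the given tuple, and use Proposition 12. The same argument solves subpower membership in NC for every finite algebra with a term satisfying (1). ∎

This also covers the languages of [5]. They are strongly balanced and hence have a Mal'tsev polymorphism. The algorithm of [5] that builds a free decision diagram has constant recursion depth. Each call needs only satisfiability tests with fixed values and the connected components of a graph. So this algorithm runs in NC as well.

## 6 Lower Bounds

*Proof of Theorem 4.2.* Without few subpowers, $\langle\Gamma\rangle$ contains $2^{2^{\Omega(n)}}$ relations of arity $n$ [6, Theorem 3.12]. Distinct relations need distinct encodings, which gives the size bound.

By Barto's theorem [3], the polymorphism algebra of such a finite language does not generate a congruence modular variety. In that case, entailment of pp-formulas is coNP-hard by Bova, Chen and Valeriote [7]. ∎

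Theorem 5.2 is the hardness part of the counting dichotomy of Bulatov [8], in the formulation of Dyer and Richerby [15].

## 7 The Counting Case

*Proof of Theorem 5.1.* A strongly balanced language has a Mal'tsev polymorphism [15], and hence few subpowers.

Balance persists when constants are added. To see this, turn the constants into free variables, include them in the row index, and pass to a submatrix. We may therefore use all subuniverses of the algebra of idempotent polymorphisms, and all congruences on them, as additional constraints.

Let $R$ be the relation to be counted. By Proposition 12 we can test whether $R$ is empty, and compute its projection $B_x$ to each free variable $x$. If all $B_x$ are singletons, then $|R|=1$.

Otherwise, order the variables with $|B_x|>1$, and choose a maximal congruence $\theta_x$ on each $\mathbf B_x$. Let $\bar R$ be the image of $R$ in $\prod_x\mathbf B_x/\theta_x$.

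Because of the Mal'tsev operation, the forks of $\bar R$ at $x$ form a congruence of the simple algebra $\mathbf B_x/\theta_x$. If this congruence is trivial, the class at $x$ is determined by the earlier classes. Otherwise every prefix extends by every class, and we call $x$ *independent*. This can be tested in NC on two copies of the formula. Thus $\bar R$ projects bijectively onto the product of the $B_x/\theta_x$ over the independent variables.

For $\alpha$ in this product, let $N(\alpha)>0$ be the number of tuples of $R$ above $\alpha$. Introduce a free copy $x'$ of each independent variable $x$, with the constraint $x'\,\theta_x\,x$. Apply balance with one of these copies as row index and the others as column index. All entries on the relevant rows and columns are positive, so $N$ has rank one between any coordinate and the remaining ones.

Hence $N$ is a product of functions of single coordinates. For any fixed $\alpha$ we get
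$$|R|=N(\alpha)\prod_{x\text{ independent}}\ \sum_{c\in B_x/\theta_x}\frac{N(\alpha[x\mapsto c])}{N(\alpha)}.$$

The $O(n)$ numbers on the right are counts of the same kind, and we compute them in parallel. In each of them, every variable with $|B_x|>1$ is confined to one $\theta_x$-class. So $\max_x|B_x|$ decreases, and the recursion has depth at most $|D|$. The remaining arithmetic is in NC. ∎

## 8 Conclusion

Every constraint language whose definable relations have small representations in some format can be solved and compiled in NC. The same holds for counting throughout the tractable side of the counting dichotomy.

Two limitations remain. First, few subpowers is not necessary for the decision problem alone to be in NC, so we do not obtain a full classification of decision CSPs into NC and P-hard cases. Second, our exponents depend on the language, and the use of Fact C gives no explicit bound on the number of processors. We leave open whether every CSP with few subpowers lies in NC².

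## References

1. E. Aichinger, P. Mayr. Finitely generated equational classes. *J. Pure Appl. Algebra* 220, 2016.
2. E. Aichinger, P. Mayr, R. McKenzie. On the number of finite algebraic structures. *J. Eur. Math. Soc.* 16, 2014.
3. L. Barto. Finitely related algebras in congruence modular varieties have few subpowers. *J. Eur. Math. Soc.* 20, 2018.
4. L. Barto, M. Kozik, R. Willard. Near unanimity constraints have bounded pathwidth duality. LICS 2012.
5. C. Berkholz, S. Mengel, H. Wilhelm. A characterization of efficiently compilable constraint languages. STACS 2024; full version on arXiv.
6. J. Berman, P. Idziak, P. Marković, R. McKenzie, M. Valeriote, R. Willard. Varieties with few subalgebras of powers. *Trans. AMS* 362, 2010.
7. S. Bova, H. Chen, M. Valeriote. Generic expression hardness results for primitive positive formula comparison. *Inform. and Comput.* 222, 2013.
8. A. Bulatov. The complexity of the counting constraint satisfaction problem. *J. ACM* 60, 2013.
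9. A. Bulatov, V. Dalmau. A simple algorithm for Mal'tsev constraints. *SIAM J. Comput.* 36, 2006.
10. A. Bulatov, P. Mayr, Á. Szendrei. The subpower membership problem for finite algebras with cube terms. *Log. Methods Comput. Sci.* 15, 2019.
11. J. Bulín, M. Kompatscher. Polynomial definability in constraint languages with few subpowers. arXiv:2305.01984.
12. V. Dalmau. Linear Datalog and bounded path duality of relational structures. *Log. Methods Comput. Sci.* 1, 2005.
13. A. Darwiche, P. Marquis. A knowledge compilation map. *J. Artif. Intell. Res.* 17, 2002.
14. D. Delic, A. Syed. Maltsev constraint satisfaction problems and deterministic logspace with counting. arXiv:2609.30757.
15. M. Dyer, D. Richerby. An effective dichotomy for the counting constraint satisfaction problem. *SIAM J. Comput.* 42, 2013.
16. R. Freese, R. McKenzie. *Commutator Theory for Congruence Modular Varieties.* Cambridge University Press, 1987.
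17. D. Geiger. Closed systems of functions and predicates. *Pacific J. Math.* 27, 1968.
18. D. Harris. Derandomized concentration bounds for polynomials, and hypergraph maximal independent set. *ACM Trans. Algorithms* 15, 2019.
19. P. Idziak, P. Marković, R. McKenzie, M. Valeriote, R. Willard. Tractability and learnability arising from algebras with few subpowers. *SIAM J. Comput.* 39, 2010.
20. K. Kearnes, Á. Szendrei. Clones of algebras with parallelogram terms. *Int. J. Algebra Comput.* 22, 2012.
21. B. Larose, P. Tesson. Universal algebra and hardness results for constraint satisfaction problems. *Theoret. Comput. Sci.* 410, 2009.
22. E. Luks. Parallel algorithms for permutation groups and graph isomorphism. FOCS 1986.
23. P. McKenzie, S. Cook. The parallel complexity of abelian permutation group problems. *SIAM J. Comput.* 16, 1987.
24. T. Pirashvili. Higher additivizations. *Trudy Tbiliss. Mat. Inst. Razmadze* 91, 1988.
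25. S. Sam, A. Snowden. Gröbner methods for representations of combinatorial categories. *J. Amer. Math. Soc.* 30, 2017.
26. P. Wynne. Structure and complexity of 2-nilpotent Mal'cev algebras. arXiv:2608.18917.
27. A. Djament. Catégories de foncteurs en grassmanniennes et filtration de Krull. arXiv:math/0611861.
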